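\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathsf K}
\newcommand{\ts}{\mathsf t}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Large deviations of non-Gaussian determinants]
{Lower large deviations of random determinants for arbitrary entry distributions}
\author{Claude}
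\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be an $n\times r$ matrix with i.i.d.\ real entries, let $W=B'B/n$ and
$r/n\to T<1$. For Gaussian entries $\det W$ is a product of independent
variables, and Rouault computed its large deviations at speed $n^2$. We remove
the Gaussian assumption for the lower tail. For \emph{every} entry distribution,
random signs included, we find the limit of
$n^{-2}\log\E\exp(-\frac n2\tr f(W))$ when $f$ is a positive mixture of the
functions $\log(1+tx)$. This covers regularized determinants and the nuclear
norm, with no smallness condition. The distribution enters only through the
entropy cost of changing its variance. For every bounded density we deduce the
exact rate of the lower tail of $\log\det W$ at all levels. The proof replaces
the columns by Gaussian ones. It rests on a structure theorem which describes
all low-dimensional marginals of a high-dimensional random vector up to a list of
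subexponential size.
\end{abstract}
\maketitle

\section{Introduction}

The Gram determinant of $r$ random vectors of $\R^n$ is the squared volume of
the parallelotope they span. In statistics it is the generalized variance, and
its regularized form $\det(I+tB'B/n)$ gives the mutual information of a
multi-antenna channel. In these settings one wants to know how unlikely it is
for the determinant to be much smaller than usual.

When the entries of the $n\times r$ matrix $B$ are standard Gaussian, two methods
answer the question. The decomposition method writes $\det B'B$ as a product of
independent Gamma variables. Rouault \cite{Rou} used it to obtain large deviation
principles (LDP) at speed $n^2$ in the Laguerre, Uniform Gram and Jacobi
ensembles. The spectral method starts from the joint density of the eigenvalues
and the LDP for their empirical distribution \cite{BAG,HP}; see \cite{KMMC} for
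regularized determinants. Both methods need invariance by rotation. As Rouault
observes in \cite[Section 4.4]{Rou}, for general entries the product formula
survives but the law of its factors is lost.

Fluctuations have since been understood for general entries
\cite{NV,BPZ,LSSX}. Large deviations at speed $n^2$ have not, and they are a
well-known open problem \cite{Gui}. Concentration inequalities give the order
$n^2$ but not the rate \cite{GZ}. Exact rates are known in other regimes: for
entries with stretched exponential tails \cite{BC,Gro}, for sparse matrices
\cite{Aug}, for the largest eigenvalue \cite{GH}, and for eigenvalues on a much
larger scale than the bulk \cite{CV}. For the bulk of a dense sub-Gaussian
matrix, the recent work \cite{BH} proposes a formal rate function for small
perturbations of the Gaussian law.

In this paper we solve the lower tail problem for determinants. Theorem
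\ref{main} gives the Laplace transform at speed $n^2$ for a cone of linear
statistics containing the regularized log-determinants, with no assumption on
the law $p$ of the entries. Theorem \ref{tail} gives the whole lower tail of
$\log\det B'B$ for every bounded density. The answer has a simple meaning. The
entries adopt a new law $\nu$, at the price given by Sanov's theorem. The mean of
$\nu$ contributes a matrix of rank one, which the determinant does not see at
this speed, and the variance of $\nu$ fixes the scale. The shape of the spectrum
is then deformed at the same price as in the Gaussian case. The main point is
that no other strategy does better, even when $p$ is discrete or multimodal. We
do not treat the upper tail, nor the full LDP for the spectral distribution.

The proof writes a negative power of the determinant as a Gaussian integral over
an auxiliary matrix, and applies the decomposition method to that matrix. One
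column of $B$ then interacts with the others through inner products of two
high-dimensional vectors. These vectors may be exponentially atypical, so the
central limit theorem for typical directions \cite{Sud,DF} is not enough. Theorem
\ref{cover} replaces it by a statement about all directions.

Section 2 fixes the notation and recalls what we use from the literature. The
results are stated in Section 3. Section 4 relates general entries to the
invariant ensembles and gives the lower bound. Sections 5, 6 and 7 contain the
remaining proofs.

\section{Notation and known facts}

A prime denotes transposition and $|\cdot|$ is the Euclidean or Hilbert--Schmidt
norm. We write $\gamma_\sigma$ for $\mathcal N(0,\sigma^2)$, with
$\gamma_0=\delta_0$. Constants $C$ do not depend on $n$ and may change from line
to line.

\subsection{The model}
The matrix $B$ is $n\times r$, its entries are independent with law $p$, and
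\[ W=B'B/n,\qquad r/n\to T\in(0,1). \]
Let $\mathcal T$ be the cone of functions
\[ f(x)=\int_0^\infty\log(1+tx)\,\vartheta(dt),\qquad \vartheta\ge0,\quad
\int\log(1+t)\,\vartheta(dt)<\infty . \]
These are the Thorin--Bernstein functions without affine part \cite{SSV}. They
are nondecreasing, concave and $o(x)$ at infinity. The cone contains
$\theta\log(1+tx)$, and also $\theta x^q$ for $0<q<1$ (take $\vartheta$
proportional to $t^{-q-1}dt$). We call $f$ \emph{elementary} if
\begin{equation}\label{elem}
f(x)=\theta\sum_{g=1}^m\log(1+t_gx),\qquad \theta,t_1,\dots,t_m>0 .
\end{equation}

\subsection{The Laguerre and Uniform Gram ensembles}
Let $p=\gamma_1$. By Hiai and Petz \cite{HP} (see \cite[Section 4.1]{Rou}), the
empirical spectral distribution $\mu_n$ of $W$ satisfies an LDP at speed $nr$,
for the weak topology, with the good convex rate function
\begin{equation}\label{HPrate}
I^{sp}(\mu)=\frac12\int\big(x-(1-T)\log x\big)d\mu(x)
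-\frac T2\iint\log|x-y|\,d\mu(x)d\mu(y)+c_T .
\end{equation}
The constant $c_T$ makes $I^{sp}$ vanish at the Mar\v cenko--Pastur law, whose
mean is $1$. For $f\in\mathcal T$ and $v\ge0$ put
\begin{equation}\label{Phi}
\Phi_f(v)=\inf\Big\{I^{sp}(\mu)+\frac12\int f(vx)\,d\mu(x)\ :\ \int x\,d\mu(x)=1\Big\}.
\end{equation}
This function is concave and $0\le\Phi_f\le f/2$, so it is continuous on
$[0,\infty)$.

Let $\cJ(u)=u\log u-u+1$ and, for $0<\theta<1-T$,
\[ G_T(\theta)=\frac12\int_0^T\big[\cJ(1-t-\theta)-\cJ(1-t)-\cJ(1-\theta)\big]dt . \]
This is the limiting cumulant generating function of the Uniform Gram
determinant, that is, of the Hadamard ratio. For $p=\gamma_1$, the Bartlett
decomposition gives \cite[Sections 6.1 and 6.3]{Rou}
\begin{equation}\label{Bart}
\lim_n n^{-2}\log\E(\det W)^{-\theta n/2}=G_T(\theta)+\tfrac T2\cJ(1-\theta).
\end{equation}

\subsection{Entropy}
We write $H(\nu|p)=\int\log(d\nu/dp)\,d\nu$ for relative entropy, $I(\cdot\,;\cdot)$
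for mutual information and $\Ent$ for Shannon entropy. When a random element $Y$
has been given a reference law, $D(Y)$ is the relative entropy of its law with
respect to the reference. Likewise $D(Y|X)$ is the mean relative entropy of its
conditional law, so that $D(Y|X)=D(Y)+I(Y;X)$. We use the chain rules freely, as
well as the Gibbs formula
\begin{equation}\label{Gibbs}
\log\int e^h\,dP=\sup_Q\Big\{\int h\,dQ-H(Q|P)\Big\}.
\end{equation}

\subsection{Two geometric estimates}\label{geom}
By Sudakov's inequality \cite[Section 3.3]{LT}, an ellipsoid with semi-axes $e_i$
is covered by at most $\exp(C\sum e_i^2/R^2)$ balls of radius $R$ centered in it.
By Rudelson and Vershynin \cite{RV}, if a random vector has independent
coordinates with densities bounded by $A$, its orthogonal projection on any
subspace of dimension $q$ has a density bounded by $(CA)^q$. Both constants are
absolute.

\section{Main results}

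\subsection{Arbitrary entries}

\begin{theorem}\label{main}
For every probability measure $p$ on $\R$ and every $f\in\mathcal T$,
\begin{equation}\label{formula}
\lim_n\frac1{nr}\log\E\exp\Big(-\frac n2\tr f(W)\Big)=\Lambda_f(p)
:=-\inf_\nu\big\{H(\nu|p)+\Phi_f(\Var\nu)\big\},
\end{equation}
where $\nu$ runs over the probability measures on $\R$ with finite variance.
\end{theorem}

\begin{remark}
The convex function $\theta\mapsto\Lambda_{\theta f}(p)$ is differentiable at all
but countably many $\theta>0$. At such a point write its derivative as $-\xi/2$.
The usual exponential tilting argument \cite[Section 2.3]{DZ} gives
\[ \frac1{nr}\log\PP\big(r^{-1}\tr f(W)\le\xi+\eps\big)\longrightarrow
\Lambda_{\theta f}(p)+\frac{\theta\xi}2 \]
when $n\to\infty$ (along upper or lower limits) and then $\eps\downarrow0$.
\end{remark}

\begin{remark}
For uniform signs, \eqref{formula} reads
\[ \Lambda_f=-\min_{0\le c\le1}\Big\{\frac{1+c}2\log(1+c)+\frac{1-c}2\log(1-c)
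+\Phi_f(1-c^2)\Big\}. \]
If $f$ is $1$-Lipschitz, the minimum is at $c=0$, since the entropy term is at
least $c^2/2$. For a large multiple of any $f\neq0$ we have $\Phi_f(1)>\log2$,
and the minimum is at some $c>0$. The formula holds on both sides of this
transition.
\end{remark}

\begin{remark}
For $r/n\to1$ the limit in \eqref{formula} also exists, and it is the limit of
the right side $\Lambda_{f,T}$ as $T\uparrow1$. Indeed, deleting columns bounds
the upper limit by $T\Lambda_{f,T}$. Adding rows and using $f(x/T)\le f(x)/T$
bounds the lower limit from below by $\Lambda_{f,T}$.
\end{remark}

\subsection{The lower tail of the determinant}
If $p$ has an atom, $W$ is singular with probability $e^{-O(n)}$, and the
regularization in Theorem \ref{main} is necessary. If $p$ has a bounded density,
it can be removed. For $0<\theta<1$ put
\begin{equation}\label{Sp}
\begin{split}
S_p(\theta)&=\sup_\nu\Big\{-H(\nu|p)-\frac\theta2\log\Var\nu\Big\}\\
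&=\max_{\lambda>0,\ c\in\R}\Big\{\frac\theta2\log\frac{e\lambda}\theta
+\log\int e^{-\lambda(x-c)^2/2}\,p(dx)\Big\}.
\end{split}
\end{equation}
The two expressions agree by \eqref{Gibbs} and the identity
$-\theta\log v=\max_\lambda\{\theta\log(e\lambda/\theta)-\lambda v\}$. The last
integral is at most $\min(1,C\lambda^{-1/2})$ and vanishes as $|c|\to\infty$.
Hence the maximizers form a nonempty compact set, and $S_p(0+)=0$.

\begin{theorem}\label{tail}
Assume only that $p$ has a bounded density, and let $L_T=G_T+TS_p$.
\begin{enumerate}
\item For $0<\theta<1-T$,
\[ \lim_n n^{-2}\log\E(\det W)^{-\theta n/2}=L_T(\theta). \]
\item For every $\xi\in\R$,
\[ \lim_n n^{-2}\log\PP\big(n^{-1}\log\det W\le\xi\big)=-\cR(\xi),\qquad
\cR(\xi)=\sup_{0<\theta<1-T}\Big\{-\frac{\theta\xi}2-L_T(\theta)\Big\}. \]
\end{enumerate}
\end{theorem}

For $p=\gamma_1$ one finds $S_p(\theta)=\cJ(1-\theta)/2$ and recovers Rouault's
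rate. In that case $L_T$ is a sum of two terms because the norms of the columns
are independent of their directions. The theorem shows that the sum persists
without this independence.

\subsection{Marginals of a random vector}
A random vector $x\in\R^N$ is called \emph{$K$-regular} if $\E x=0$, $\E xx'=I$ and
\[ \big|\E[\varphi(x)(xx'-I)]\big|\le K\qquad
\text{for every measurable }\varphi:\R^N\to[-1,1]. \]
For $y\in\R^{N\times m}$, the vector $y'x$ is an $m$-dimensional marginal of $x$.

\begin{theorem}\label{cover}
Fix $m$ and $K,R,\zeta,\kappa>0$, and let $N$ be large enough. Let $x\in\R^N$ be
$K$-regular. Let $\mathcal L$ be a subspace of $\R^{N\times m}$ and $\mathcal B$
a ball of radius $R$ in $\mathcal L$ whose center has norm at most $N$. There is
a set $\mathcal Z\subset\mathcal L$ of at most $e^{\kappa N}$ points with the
following property. For every $y\in\mathcal B$ there is $z\in\mathcal Z$ such
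that $|y-z|\le R$ and
\begin{equation}\label{char}
\Big|\E e^{i\langle x,y\omega\rangle}
-e^{-|(y-z)\omega|^2/2}\,\E e^{i\langle x,z\omega\rangle}\Big|\le\zeta
\qquad(\omega\in\R^m,\ |\omega|\le1/\zeta).
\end{equation}
\end{theorem}

Thus every marginal is approximately a marginal from a short list plus an
independent Gaussian vector. For independent signs, $z$ collects the large
coordinates of $y$. The theorem needs no product structure.

\section{Connections with the invariant ensembles}

In this section $f$ is elementary, as in \eqref{elem}. Put
$s=\lfloor\theta n\rfloor$. Let $X=[X^1,\dots,X^m]$, where the blocks $X^g$ are
independent $r\times s$ matrices with i.i.d.\ $\mathcal N(0,t_g/n)$ entries. Then
\begin{equation}\label{rep}
\K(B):=\prod_g\det(I+t_gW)^{-s/2}=\E_X\,e^{-|BX|^2/2}
=\E_X\prod_{i=1}^ne^{-|X'b_i|^2/2},
\end{equation}
where the $b_i$ are the rows of $B$. Since $B'B$ and $BB'$ have the same nonzero
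eigenvalues, a similar formula holds with the columns. Note that
$0\le\log\K(B)+\frac n2\tr f(W)\le C\tr W$.

\subsection{A H\"older inequality}
For a finite measure $p$ let $\|p\|_n=(\int\K\,dp^{\otimes nr})^{1/nr}$. The next
lemma is a form of the norming property of complete bipartite graphs \cite{Hat}.

\begin{lem}\label{holder}
For finite measures $p_{ij}$ we have
$\int\K\,d\bigotimes_{ij}p_{ij}\le\prod_{ij}\|p_{ij}\|_n$. Consequently
$\|p+q\|_n\le\|p\|_n+\|q\|_n$.
\end{lem}

\begin{proof}
Given $X$, the integral over $B$ in \eqref{rep} is a product over the rows. By
H\"older's inequality in $X$, the left side is at most the geometric mean, over
$i$, of the integrals in which all rows have the law of row $i$. Apply the same
argument to the columns of each of these. For the last claim, expand
$(p+q)^{\otimes nr}$.
\end{proof}

\subsection{The lower bound}
We average over rotations, a standard device (compare \cite[Lemma 3.3]{HC}).

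\begin{prop}\label{lower}
Let the rows of $B$ be i.i.d.\ with any law $P$ on $\R^r$. Let $v>0$ and
$c\in\R^r$ with $|c|^2=O(n)$. Then
\[ \log\E e^{-\frac n2\tr f(W)}\ge n\log P(|b-c|^2\le vr)-nr\,\Phi_f(v)-o(n^2). \]
\end{prop}

\begin{proof}
Restrict to the event that all rows satisfy $|b_i-c|^2\le vr$. There $\tr W=O(n)$.
By interlacing, subtracting $c$ from all rows changes $\tr f(W)$ by $O(\log n)$.
So we may assume $c=0$ and work with $\K$. Put
$z(X)=\int_{|b|^2\le vr}e^{-|X'b|^2/2}dP(b)$. If $O$ is a Haar orthogonal matrix,
Jensen's inequality gives
\[ \E z(X)^n=\E z(OX)^n\ge\E_X\big(\E_Oz(OX)\big)^n
\ge P(|b|^2\le vr)^n\ \E\K(\sqrt{vr}\,\Omega), \]
where the rows of $\Omega$ are independent and uniform on the unit sphere.

Let $G$ be a standard Gaussian $n\times r$ matrix, and $v_\delta=v/(1-\delta)$.
Let $\mathcal A$ be the event that all rows of $G$ have squared norm at least
$(1-\delta)r$. Since $\K$ decreases when a row is dilated,
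\[ \E\K(\sqrt{vr}\,\Omega)\ge\E[\K(\sqrt{v_\delta}\,G);\mathcal A]. \]
Fix $\mu$ with mean $1$ and $I^{sp}(\mu)<\infty$. Take $A$ such that
$\int(x\wedge A)\,d\mu>1-\delta/2$, and such that the event
$\{\int x\,d\mu_n>A\}$ has probability at most $e^{-nr(I^{sp}(\mu)+1)}$. Here
$\mu_n$ is the spectral distribution of $G'G/n$.

The eigenvectors of $GG'$ are Haar distributed. By concentration on the sphere,
$\mathcal A$ has conditional probability $1-o(1)$ given the spectrum, uniformly
on $\{\int(x\wedge A)\,d\mu_n>1-\delta/2\}$. Moreover
$\int f(v_\delta x)\,d\mu_n$ is weakly continuous on measures of mean at most
$A$. The LDP lower bound on small neighborhoods of $\mu$ now gives
\[ \liminf_n\frac1{nr}\log\E\K(\sqrt{vr}\,\Omega)
\ge-I^{sp}(\mu)-\frac12\int f(v_\delta x)\,d\mu . \]
Let $\delta\to0$ and optimize over $\mu$.
\end{proof}

\subsection{Comparison with Gaussian entries}
Put $\ell(\sigma)=-\inf_\mu\{I^{sp}(\mu)+\frac12\int f(\sigma^2x)\,d\mu\}$, so
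that $\ell(0)=0$. By the upper bound in Varadhan's lemma \cite[Lemma 4.3.6]{DZ},
\begin{equation}\label{gaussup}
\limsup_n\log\|\gamma_\sigma\|_n\le\ell(\sigma).
\end{equation}
For $\lambda\ge0$ let $F(\lambda)=\sup_c\log\int e^{-\lambda(x-c)^2/2}p(dx)$.

\begin{lem}\label{tangent}
Let $p$ have compact support and let $\zeta_0>0$. There is a finite set
$\cG\subset[0,\infty)$ containing $0$ such that, for all $\lambda\ge0$,
\[ F(\lambda)\le\Lambda_f(p)+\zeta_0
+\max_{\sigma\in\cG}\big\{-\ell(\sigma)-\tfrac12\log(1+\lambda\sigma^2)\big\}. \]
\end{lem}

\begin{proof}
Let $\Phi^*(\lambda)=\sup_{v\ge0}\{\Phi_f(v)-\lambda v/2\}$. By \eqref{Gibbs},
\[ F(\lambda)=\sup_\nu\{-H(\nu|p)-\tfrac\lambda2\Var\nu\}\le\Lambda_f(p)+\Phi^*(\lambda). \]
We claim that for $\lambda>0$
\begin{equation}\label{claim}
\inf_{\sigma\ge0}\big\{\ell(\sigma)+\tfrac12\log(1+\lambda\sigma^2)\big\}\le-\Phi^*(\lambda).
\end{equation}
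The functional $\mathcal E(\mu)=I^{sp}(\mu)-\frac12(\int x\,d\mu-1)$ is convex. By
\eqref{HPrate}, it decreases by $\frac12\log v$ when $\mu$ is dilated by $v$. Hence
\[ \psi(v):=\Phi_f(v)-\tfrac12\log v
=\inf\Big\{\mathcal E(\mu)+\frac12\int f\,d\mu:\int x\,d\mu=v\Big\} \]
is convex, and
$\ell(\sigma)=-\inf_v\{\psi(v)+\frac12(v\sigma^{-2}-1+\log\sigma^2)\}$. Since
$\psi$ is convex and $o(v)$ at infinity, it is nonincreasing.

Let $v_0$ attain $\Phi^*(\lambda)$. If $v_0=0$, take $\sigma=0$. Otherwise $\psi$
is touched from above at $v_0$ by a smooth function of slope $-u_0/2$, where
$u_0=1/v_0-\lambda$. So this is the derivative of $\psi$ at $v_0$, and $u_0\ge0$.
For $\sigma^{-2}=u>u_0$ and all $v$ we get $\psi(v)+uv/2\ge\psi(v_0)+u_0v_0/2$.
Therefore
\[ \ell(\sigma)+\tfrac12\log(1+\lambda\sigma^2)
\le-\Phi^*(\lambda)+\tfrac12\log\big(v_0(u+\lambda)\big). \]
Letting $u\downarrow u_0$ proves \eqref{claim}.

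For $\lambda\ge\bar\lambda:=\theta\sum t_g$ we have $\Phi^*(\lambda)=0$, and
$\sigma=0$ will do. Cut $[0,\bar\lambda]$ into finitely many intervals on which
the continuous function $F$ varies by at most $\zeta_0/2$. On each of them use a
$\sigma$ that achieves \eqref{claim} within $\zeta_0/2$ at the right endpoint.
\end{proof}

\section{Proof of Theorem \ref{cover}}

We show that the gradient of a normalized characteristic function hardly changes
under a large Gaussian perturbation of its argument. It can then take only few
essentially different values. This last step is the Gaussian shift proof of the
dual Sudakov inequality \cite[Section 3.3]{LT}. Its use here was suggested by
Lata{\l}a's entropy estimates for Gaussian chaoses \cite{Lat}.

Taking $\varphi=\operatorname{sign}(|x|^2-N)$ gives
$\E\big||x|^2-N\big|\le K\sqrt N$. So the shell
$\mathcal S=\{\big||x|^2-N\big|\le N^{3/4}\}$ has probability at least
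$1-KN^{-1/4}$.

\begin{lem}\label{net}
Fix $K,R_1,\eta,\kappa_1>0$ and let $N$ be large enough. Let $\varphi$ be
complex, supported on $\mathcal S$, with $|\varphi|\le1$, and put
\[ \Psi(u)=e^{|u|^2/2}\,\E[\varphi(x)e^{i\langle x,u\rangle}],\qquad u\in\R^N . \]
Then $\{\nabla\Psi(u):|u|\le R_1\}$ contains an $\eta$-net of at most
$e^{\kappa_1N}$ points.
\end{lem}

\begin{proof}
Write $e_u=\varphi(x)e^{|u|^2/2+i\langle x,u\rangle}$. Then
\begin{align*}
\nabla\Psi&=\E[e_u(u+ix)],\\
\nabla^2\Psi&=\E[e_u(uu'+i(xu'+ux')+I-xx')],\\
\Delta\nabla\Psi&=\E[e_u(u+ix)(|u|^2+2i\langle x,u\rangle+N-|x|^2+2)].
\end{align*}
Bessel's inequality gives $|\E[hx]|^2\le\E|h|^2$ for scalar $h$. Together with
regularity, it shows that on a ball of fixed radius
\[ |\nabla\Psi|\le C,\qquad|\nabla^2\Psi|\le C,\qquad|\Delta\nabla\Psi|\le CN^{3/4}, \]
where $C$ depends only on $K$ and on the radius.

Let $\mathbf B$ be a Brownian motion in $\R^N$. Fix $L$ and put $t=L^2/N$. With
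probability at least $3/4$, $\mathbf B$ stays in the ball of radius $2L$ up to
time $t$. Apply It\^o's formula to $\nabla\Psi(u+\mathbf B)$, stopped when
$\mathbf B$ leaves this ball. Its increment over $[0,t]$ has $L^2$ norm at most
$C(\sqrt t+tN^{3/4})=o(1)$. Hence for large $N$ and all $|u|\le R_1$, the set
\[ A_u=\{v:|\nabla\Psi(v)-\nabla\Psi(u)|<\eta/2\} \]
has measure at least $1/2$ under $\mathcal N(u,tI)$. By the Cauchy--Schwarz
inequality its measure under $\mathcal N(0,tI)$ is at least
$\frac14e^{-R_1^2/t}$. Points with $\eta$-separated gradients have disjoint sets
$A_u$, so there are at most $4e^{R_1^2N/L^2}$ of them. Choose $L$ large.
\end{proof}

We now prove the theorem. As long as $|y|,|z|\le2N$, it is enough to check
\eqref{char} with $\zeta/2$ on its right side, for $\omega$ in a grid of mesh
$N^{-2}$. This grid has polynomial size.

Fix $z\in\mathcal L$. For $\omega$ in the grid, let $\Psi$ correspond to
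$\varphi=\mathbf 1_{\mathcal S}\,e^{i\langle x,z\omega\rangle}$. Take the net of
Lemma \ref{net} with $R_1=R/\zeta$ and $\eta=\zeta^2/(8R)$. Its points have norm
at most a constant $C_1$ which does not depend on $\kappa_1$.

Suppose that $y\in\mathcal L$, that $|y-z|\le R$, and that the check fails at
$\omega$. Put $u=(y-z)\omega$. Then $|\Psi(u)-\Psi(0)|\ge\zeta/4$ for large $N$,
so $|\langle u,\nabla\Psi(\rho u)\rangle|\ge\zeta/4$ for some $\rho\in[0,1]$.
Hence a point $q$ of the net has $|\langle u,q\rangle|\ge\zeta/8$. One of the
four vectors $v=\pm\operatorname{Re}q,\ \pm\operatorname{Im}q$ satisfies
$\langle y-z,v\omega'\rangle\ge\zeta/16$. Let $e$ be the projection of
$(\zeta/C_1)\,v\omega'$ on $\mathcal L$, and $c=\zeta^2/(16C_1)$. Then $|e|\le1$
and $\langle y-z,e\rangle\ge c$, so that
\[ |y-(z+ce)|^2\le|y-z|^2-c^2 . \]

Start with $z$ at the center of $\mathcal B$, and replace $z$ by $z+ce$ whenever
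the check fails. This stops after at most $R^2/c^2$ steps. Each $z$ has at most
$N^{C}e^{\kappa_1N}$ possible successors, whatever $y$ is. With
$\kappa_1=\kappa c^2/(2R^2)$, the set $\mathcal Z$ of all points that can be
reached has the required size. \qed

\section{Proof of Theorem \ref{main}}

\subsection{Reductions}
It suffices to treat compactly supported $p$ and elementary $f$. To see this,
note first that \eqref{formula} extends by homogeneity to finite measures $p$.
By truncating and discretizing $\vartheta$, we find for each $\eps>0$ an
elementary $f_\eps$ with $f_\eps\le f\le f_\eps+\eps(1+x)$. (The case $f=0$ is
trivial.) If $p$ has compact support, replacing $f$ by $f_\eps$ changes both sides
of \eqref{formula} by $O(\eps)$.

For general $p$, let $p_R$ be its restriction to $[-R,R]$. Conditioning $\nu$ on
$[-R,R]$ shows that $\Lambda_f(p_R)\uparrow\Lambda_f(p)$, which gives the lower
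bound. For the upper bound, replace $f$ by $f_\eps$ and use Lemma \ref{holder} in
the form $\|p\|_n\le\|p_R\|_n+p(|x|>R)$. Then let $n\to\infty$, $\eps\to0$ and
$R\to\infty$, in this order.

From now on $p$ has compact support, $f$ is as in \eqref{elem}, and
$\Lambda=\Lambda_f(p)\le0$. Let $\nu$ be given, let $v>\Var\nu$, and let all
coordinates of $c$ equal the mean of $\nu$. By the lower bound in Sanov's theorem,
$p^{\otimes r}(|b-c|^2\le vr)\ge e^{-rH(\nu|p)-o(r)}$. So Proposition \ref{lower}
gives the lower bound in \eqref{formula}. It remains to prove
\begin{equation}\label{goal}
\limsup_n\log\|p\|_n\le\Lambda .
\end{equation}
Fix $\zeta_0>0$ and the set $\cG$ of Lemma \ref{tangent}. In this section,
constants $C$ depend only on $p$, $f$, $T$ and $\cG$.

\subsection{The contribution of one column}
Let $\ts=\operatorname{diag}(t_1,\dots,t_m)$. For $a\in(0,\infty)^m$ and
$h\in\R^m$ put
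\[ q_a(h)=\int e^{-|h+xa|^2/2}\,p(dx),\qquad
\chi(a)=\frac\theta2\sum_g\Big(\frac{a_g^2}{\theta t_g}-1-\log\frac{a_g^2}{\theta t_g}\Big). \]
Let $a^*$ be the zero of $\chi$. Put
$C_*=\frac12|a^*|^2\max_{\sigma\in\cG}\sigma^2$ and $\chi_*=\min(\chi,C_*)$. For
a positive semidefinite matrix $M$ of size $d\le n$ define
\begin{multline}\label{defH}
\cH(M)=\sup\Big\{-\ell(\sigma)-\chi(a)
+\frac12\big[m+\log\det w-\tr w(I+\sigma^2aa')\big]\\
-\frac1{2n}\log\det(I+M\otimes\ts w)\Big\},
\end{multline}
the supremum being over $\sigma\in\cG$, $\chi(a)\le C_*$ and $0\prec w\preceq I_m$.
We shall see that $\cH(M)$ is a gain that a Gaussian column can achieve when the
rest of each row has second moment matrix $M$.

The last determinant is $\prod_g\det(I+w_gM)$, where the $w_g\in(0,C]$ are the
eigenvalues of $\ts w$. So $\cH$ is convex, and
\begin{gather}
-C\sqrt{\tr M/n}\le\cH(M)\le C,\label{H1}\\
\cH(M+cc')\ge\cH(M)-\frac Cn\log(2+|c|^2),\qquad
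\cH(M)\ge\cH(\bar M)-\frac Cn M_{dd}.\label{H2}
\end{gather}
Here $\bar M$ is $M$ without its last row and column. For the lower bound in
\eqref{H1}, take $\sigma=0$, $a=a^*$ and $w=I$.

Fix $\eps\in(0,1)$. For a random vector $b$ and a random element $X$ put
\[ \cV(b|X)=\sup_U\Big\{\E\,\cH\big(\E[bb'|X,U]\big)-\frac1{\eps n}I(b;U|X)\Big\}, \]
where $U$ is any random element coupled with $(b,X)$. We write $\cV(b)$ when there
is no $X$. Finally, let $\pi$ be the law of a $d\times m$ matrix with independent
entries, those of column $g$ being $\mathcal N(0,t_g/n)$.

\begin{prop}\label{one}
Fix $\eps,\zeta\in(0,1)$, let $n$ be large enough and $Tn/2\le d\le n$. Let
$a\in(0,\infty)^m$. Let $(b,Y)$ be any random pair in $\R^d\times\R^{d\times m}$,
the reference law of $Y$ being $\pi$, with
$\Xi:=1+(\E|b|^2+D(Y))/n<\infty$. Then
\begin{equation}\label{oneineq}
\E\log q_a(Y'b)-I(b;Y)-\frac1nD(Y)\le\Lambda+\zeta_0+\chi_*(a)+\cV(b)+\zeta\,\Xi .
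\end{equation}
\end{prop}

\begin{proof}
We use a large parameter $K$ and a small parameter $\kappa$, both fixed in terms
of $\eps$ and $\zeta$ at the end. Put $N=dm$.

\smallskip\noindent\emph{First step: decomposition of $Y$.}
Suppose that $x$ is centered with identity covariance and is not $K$-regular.
Choose $\varphi$ such that $\Delta=\E[\varphi(x)(xx'-I)]$ has $|\Delta|>K$. Draw a
sign with conditional probabilities $\frac12(1\pm\varphi(x)/2)$. Its two values
have probabilities $\pi_\pm\in[\frac14,\frac34]$. The conditional second moment
matrices are $M_\pm=I\pm\Delta/(4\pi_\pm)\preceq3I$. Since
$\log u\le u-1-(u-1)^2/18$ on $(0,3]$,
\[ \pi_+\log\det M_++\pi_-\log\det M_-\le-K^2/72 . \]
The conditional covariances are smaller than $M_\pm$.

We build a finite-valued label $U_1$ from $Y$ and independent randomness, in
successive rounds. Let $\Gamma=\Gamma_{U_1}$ be the covariance of $Y$ given $U_1$.
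It is invertible because $Y$ has a density. Call a value of $U_1$ regular if,
given this value, $x=\Gamma^{-1/2}(Y-\E[Y|U_1])$ is $K$-regular. In each round,
split every irregular value as above. Let $Q$ be the sum of the probabilities of
all values split so far. Then $\Ent(U_1)\le Q$, and $\E\log\det\Gamma$ has
decreased by at least $QK^2/72$.

Let $\Gamma_0$ be the covariance of $\pi$. By \eqref{Gibbs}, $\E|Y|^2\le C\Xi$, so
initially $\log\det(\Gamma_0^{-1}\Gamma)\le Cn\Xi$. Gaussian laws maximize entropy
for a given covariance, so at every stage
\begin{equation}\label{entY}
D(Y)+\Ent(U_1)\ge\E H\big(\mathcal N(0,\Gamma)\,|\,\pi\big)
\ge-\frac N2-\frac12\E\log\det(\Gamma_0^{-1}\Gamma).
\end{equation}
For large $K$ it follows that
\begin{equation}\label{entU}
\Ent(U_1)\le Q\le Cn\,\Xi/K^2 .
\end{equation}
Since $Q$ stays bounded, we can stop at a round where the irregular values have
total probability at most $1/K$.

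For a fixed vector $\mathsf b$ put $\bar q(\mathsf b)=\E[q_a(Y'\mathsf b)|U_1]$.
We have $I(b;Y)\ge I(b;Y|U_1)$. Apply \eqref{Gibbs} to the law of $Y$ given
$(b,U_1)$, and use \eqref{entY}. The left side of \eqref{oneineq} is then at most
\begin{equation}\label{reduced}
\E\Big[\log\bar q(b)-\frac1nH\big(\mathcal N(0,\Gamma)\,|\,\pi\big)\Big]+\frac1n\Ent(U_1).
\end{equation}

\smallskip\noindent\emph{Second step: decomposition of $b$.}
Fix a regular value of $U_1$ with $\tr\Gamma\le K$. Define the linear map
$y:\R^d\to\R^{N\times m}$ by $y(\mathsf b)\omega=\Gamma^{1/2}(\mathsf b\otimes\omega)$.
Then $Y'\mathsf b=\E[Y|U_1]'\mathsf b+y(\mathsf b)'x$. The image of
$\{|\mathsf b|^2\le Kn\}$ is an ellipsoid whose squared semi-axes sum to at most
$K^2n$. By Section \ref{geom} it is covered by $e^{\kappa n}$ balls of radius
$R=R(K,\kappa)$.

Apply Theorem \ref{cover} to each ball, with $\mathcal L$ the range of $y$ and with
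an accuracy $\zeta_1$ to be chosen. To each $\mathsf b$ with $|\mathsf b|^2\le Kn$
it assigns a point $z=y(\mathsf b_0)$ out of a list of size $e^{C\kappa n}$. Put
\[ \tau=y(\mathsf b-\mathsf b_0)'\,y(\mathsf b-\mathsf b_0),\qquad\tr\tau\le R^2 . \]
If $\omega$ is standard Gaussian in $\R^m$ and $\hat p$ is the characteristic
function of $p$, then
$q_a(h)=\E[e^{i\langle\omega,h\rangle}\hat p(\langle\omega,a\rangle)]$. So
\eqref{char} gives, uniformly in $a$,
\[ \bar q(\mathsf b)\le\sup_h\big(q_a*\mathcal N(0,\tau)\big)(h)+C\zeta_1
\le\det(I+\tau)^{-1/2}e^{F(\lambda)}+C\zeta_1,\qquad\lambda=a'(I+\tau)^{-1}a . \]
We have $\det(I+\tau)(1+\lambda\sigma^2)=\det(I+\tau+\sigma^2aa')$. Lemma
\ref{tangent} therefore yields
\begin{equation}\label{qbar}
\log\bar q(\mathsf b)\le\Lambda+\zeta_0+\kappa
+\max_{\sigma\in\cG}\big\{-\ell(\sigma)-\tfrac12\log\det(I+\tau+\sigma^2aa')\big\}.
\end{equation}
To absorb the error $C\zeta_1$ into $\kappa$, we noted that the term $\sigma=0$ is
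at least $-R^2/2$, and we chose $\zeta_1$ small in terms of $R$ and $\kappa$.

Let $U_2$ record the point $\mathsf b_0$ assigned to $b$, together with a positive
semidefinite $\tilde\tau$, taken from a fixed finite set, such that
$|\tau-\tilde\tau|\le\kappa$. Give $U_2$ the special value ``bad'' if $U_1$ is
irregular, or $\tr\Gamma>K$, or $|b|^2>Kn$. With $U=(U_1,U_2)$ and $n$ large,
\begin{equation}\label{labels}
I(b;U)\le\Ent(U_1)+C\kappa n,\qquad\PP(\text{bad})\le C\Xi/K .
\end{equation}

\smallskip\noindent\emph{Third step: the bound for one value of $U$.}
Fix a value of $U$ which is not bad. Let $M$ and $V$ be the conditional second
moment and covariance matrices of $b$. Let $\sigma$ attain the maximum in
\eqref{qbar} with $\tilde\tau$ in place of $\tau$, and put
$w=(I+\tilde\tau+\sigma^2aa')^{-1}$. Then
\[ -\log\det(I+\tilde\tau+\sigma^2aa')
=m+\log\det w-\tr w(I+\sigma^2aa')-\tr w\tilde\tau . \]
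Averaging $\tr w\tau=\tr\big[\Gamma\big((b-\mathsf b_0)(b-\mathsf b_0)'\otimes w\big)\big]$
given $U$, we get $\tr w\tilde\tau\ge\tr[\Gamma(V\otimes w)]-C\kappa$. By
\eqref{Gibbs},
\[ \frac1nH\big(\mathcal N(0,\Gamma)\,|\,\pi\big)+\frac12\tr[\Gamma(V\otimes w)]
\ge\frac1{2n}\log\det(I+V\otimes\ts w). \]
If $\chi(a)\le C_*$, use $(\sigma,a,w)$ in \eqref{defH}. Otherwise use
$(\sigma,a^*,w)$, noting that $\frac12\sigma^2(a^*)'wa^*\le C_*$. In both cases the
integrand in \eqref{reduced} is at most $\Lambda+\zeta_0+\chi_*(a)+\cH(V)+C\kappa$.
By \eqref{H2}, for large $n$ it is at most
\[ \Lambda+\zeta_0+\chi_*(a)+\cH(M)+C\kappa . \]

For a bad value of $U$ the integrand is nonpositive. By \eqref{H1}, the same bound
then holds with the additional term $C(1+\sqrt{\tr M/n})$. By \eqref{labels} and
the Cauchy--Schwarz inequality, these terms contribute at most $C\Xi/\sqrt K$ to
the expectation. Using \eqref{entU} and \eqref{labels}, we obtain \eqref{oneineq}
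with the error $C\eps^{-1}(\kappa+K^{-1/2})\,\Xi$. It remains to take $K$ large
and $\kappa$ small.
\end{proof}

The label $U$ built above takes finitely many values. At an arbitrarily small
loss, the kernel $\PP(U\in\cdot\,|\,b)$ can be taken in a fixed countable family.
So it can be chosen measurably in the law of $(b,Y)$, and the proposition may be
applied to conditional laws and then averaged.

\subsection{Replacing a block of columns}
A \emph{hybrid} is an $n\times r$ matrix with independent entries in which each
column is i.i.d., with law either $p$ or some $\gamma_\sigma$, $\sigma\in\cG$. Its
partition function is $Z=\E\K(B)$.

\begin{prop}\label{block}
Let $\delta>0$ be small and $n$ large enough. Consider a hybrid with at least
$\delta n$ columns of law $p$. There are $1\le k\le\lceil\delta n\rceil$ and
$\sigma\in\cG$ such that
\[ \log Z\le\log Z_\sigma+nk\big(\Lambda-\ell(\sigma)+\zeta_0+C\sqrt\delta\big), \]
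where $Z_\sigma$ is the partition function after $k$ of these columns have been
given the law $\gamma_\sigma$.
\end{prop}

\begin{proof}
Put $J=\lceil1/\delta\rceil$, $\eps=\delta^J$ and $\zeta=\delta\eps$. Place the
columns of law $p$ last. Let $P$ be the law of a row and
$z(X)=\int e^{-|X'b|^2/2}dP(b)$, so that $Z=\E z(X)^n$.

Define a random pair $(X,b)$ as follows. The matrix $X$ has density $z^n/Z$ with
respect to its Gaussian law in \eqref{rep}. Given $X$, the vector $b$ has density
$e^{-|X'b|^2/2}/z(X)$ with respect to $P$. The reference laws of $X$, of $b$ and of
their functions are those induced by this Gaussian law and by $P$. Then
\begin{equation}\label{F0}
\log Z=-D(X)-nD(b|X)-\frac n2\E|X'b|^2 .
\end{equation}
Jensen's inequality in \eqref{rep} gives $\log Z\ge-Cn^2$. Hence $D(X)\le Cn^2$ and
$D(b|X)\le Cn$. Since the coordinates of $P$ are sub-Gaussian, \eqref{Gibbs} gives
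$\E|b|^2\le Cn$.

\smallskip\noindent\emph{First step: decomposition of $X$.}
Put $X_0=X$. Given $X_{l-1}$, multiply each of its $m$ blocks on the right by an
orthogonal matrix, depending only on the last row, so that the last row of block
$g$ becomes $(0,\dots,0,a_g)$ with $a_g>0$. Delete the last row. Let $Y$ be formed
by the last columns of the $m$ blocks, and let $X_l$ be what remains. Thus $X_l$ has
$r-l$ rows and $m$ blocks of $s-l$ columns. Under the reference law, $a$, $Y$ and
$X_l$ are independent, $Y$ has law $\pi$, and the $na_g^2/t_g$ are independent
chi-square variables with $s-l+1$ degrees of freedom.

Let $b^{(l)}$ consist of the first $r-l$ coordinates of $b$, and let $x$ be the next
coordinate. Then
\[ |X_{l-1}'b^{(l-1)}|^2=|X_l'b^{(l)}|^2+|Y'b^{(l)}+xa|^2 . \]
For $0\le l\le\lceil\delta n\rceil$ define
\[ \cF_l=-D(X_l)-nD(b^{(l)}|X_l)-\frac n2\E|X_l'b^{(l)}|^2,\qquad
\cV_l=\cV(b^{(l)}|X_l). \]
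By \eqref{F0}, $\cF_0=\log Z$. Since $(a,Y,X_l)$ is a function of $X_{l-1}$, the
chain rules give
\begin{align}
D(X_{l-1})&\ge D(X_l)+D(a|X_l)+D(Y|a,X_l),\label{chainX}\\
D(b^{(l-1)}|X_{l-1})&\ge D(b^{(l)}|X_l)+I(b^{(l)};a,Y|X_l)+D(x|b^{(l)},a,Y,X_l).\notag
\end{align}
The reference law of $x$ is $p$. Applying \eqref{Gibbs} to $x$, we obtain
\begin{multline*}
\frac1n(\cF_{l-1}-\cF_l)\le-\frac1nD(a|X_l)-I(b^{(l)};a|X_l)\\
+\Big\{\E\log q_a(Y'b^{(l)})-I(b^{(l)};Y|a,X_l)-\frac1nD(Y|a,X_l)\Big\}.
\end{multline*}
We bound the braces by Proposition \ref{one}, conditionally on $(a,X_l)$. The two
terms in front of the braces absorb the dependence on $a$, as follows.

First, including $a$ in the label $U$ shows that
$\cV(b^{(l)}|a,X_l)\le\cV_l+I(b^{(l)};a|X_l)$ as soon as $\eps n\ge1$.

Second, by Stirling's formula the reference density of $a$ is at most
$\exp\{-n\chi+C(l+\log n)(1+\chi)\}$. For small $\delta$, the reference expectation
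of $e^{n\chi_*(a)}$ is therefore at most $e^{C(l+\log n)}$. By \eqref{Gibbs},
$n\E\chi_*(a)\le D(a|X_l)+C\delta n$.

Altogether,
\[ \frac1n(\cF_{l-1}-\cF_l)\le\Lambda+\zeta_0+\cV_l+C\delta+\frac\zeta nD(Y|a,X_l). \]
By \eqref{chainX}, the last entropies sum over $l$ to at most $Cn^2$. Hence, for
$\eps n\le k\le\lceil\delta n\rceil$,
\begin{equation}\label{up}
\log Z\le\cF_k+nk\Big(\Lambda+\zeta_0+\frac1k\sum_{l=1}^k\cV_l+C\delta\Big).
\end{equation}

\smallskip\noindent\emph{Second step: choice of $k$.}
By \eqref{H1}, $|\cV_l|\le C$. We claim that $\cV_l\ge\cV_{l+1}-C/n$. Take any $U$
in the definition of $\cV_{l+1}$, and realize it conditionally independent of
$(b,X)$ given $(b^{(l+1)},X_{l+1})$. Then
$I(b^{(l)};U|X_l)\le I(b^{(l+1)};U|X_{l+1})$. The additional coordinate of
$b^{(l)}$ is bounded, so by \eqref{H2} it lowers $\cH$ by at most $C/n$. By
convexity, the finer conditioning can only increase $\E\cH$. This proves the claim.

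Thus $\cV_l-Cl/n$ is bounded and nonincreasing. Put $k_i=\lceil\delta^in\rceil$.
For some $1\le i\le J$, this sequence drops by at most $C\delta$ between $k_{i+1}$
and $k_i$. Take $k=k_i$. The indices $l<k_{i+1}$ form a fraction at most $\delta$
of $\{1,\dots,k\}$, so
\begin{equation}\label{avg}
\frac1k\sum_{l=1}^k\cV_l\le\cV_k+C\delta .
\end{equation}

\smallskip\noindent\emph{Third step: Gaussian columns achieve $\cV_k$.}
We show that
\begin{equation}\label{down}
\log\sum_{\sigma\in\cG}e^{-nk\ell(\sigma)}Z_\sigma\ge\cF_k+nk(\cV_k-C\sqrt\delta).
\end{equation}
Together with \eqref{up} and \eqref{avg}, this proves the proposition.

Write the new hybrid as $[\bar B,\sigma G]$, with $G$ standard Gaussian of size
$n\times k$. In \eqref{rep}, let $E_g$ be the last $k$ rows of $X^g$, and put
$L_g=(E_gE_g')^{1/2}$ and $L=[L_1,\dots,L_m]$. Rotate block $g$ so that $E_g$
becomes $[0,L_g]$. Then
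\[ |BX|^2=|\bar B\bar X|^2+|\bar B\bar Y+\sigma GL|^2 . \]
Here $\bar X$, $\bar Y$ and $L$ are independent, and $\bar X$ has the reference law
of $X_k$. The matrix $\bar Y$ has $m$ blocks of $k$ columns, with i.i.d.\
$\mathcal N(0,t_g/n)$ entries in block $g$. Integrating over $\bar Y$ and $G$, we
see that the sum in \eqref{down} equals $\E\bar z(\bar X)$, where
\[ \bar z(\bar X)=\sum_{\sigma}e^{-nk\ell(\sigma)}\,\E_{\bar B,L}\Big[e^{-|\bar B\bar X|^2/2}
\det\Big(I+\sigma^2I_n\otimes L'L+\frac{\bar B\bar B'}n\otimes\ts\otimes I_k\Big)^{-1/2}\Big]. \]

Fix $\bar X$, a triple $(\sigma,a,w)$ admissible in \eqref{defH}, and a law $\nu$
on $\R^{r-k}$ with second moment matrix $M$. We bound $\bar z$ from below by
\eqref{Gibbs}, with the following trial law. The rows of $\bar B$ are i.i.d.\ with
law $\nu$. Independently, the entries of $E_g$ are i.i.d.\
$\mathcal N(0,a_g^2/(\theta n))$. The second choice costs at most $nk\chi(a)$ in
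relative entropy.

Under the trial law $\E L_g^2\preceq a_g^2I$ and $\E|L_g^2/a_g^2-I|^2\le Ck^2/n$.
By invariance under rotation, $\E L_g=ca_gI$ with $1-C\sqrt\delta\le c\le1$. Hence
$\E L'L\preceq(aa'+C\sqrt\delta I)\otimes I_k$. Put $A=I+\sigma^2aa'$. By
concavity, the mean logarithm of the determinant above is at most
\[ k\,\E\log\det\Big(I_n\otimes A+\frac{\bar B\bar B'}n\otimes\ts\Big)+Cnk\sqrt\delta . \]

Let $e_j(M)$ be the elementary symmetric functions of the eigenvalues of $M$. For
$\alpha,u>0$, the Cauchy--Binet formula and the bound
$(nu\alpha)^{n-j}/(n-j)!\le e^{nu\alpha}$ give
\[ \E\det\Big(\alpha I_n+\frac{\bar B\bar B'}n\Big)
=\sum_j\frac{\alpha^{n-j}\,n!}{(n-j)!\,n^j}\,e_j(M)
\le e\sqrt n\ e^{n(u\alpha-1-\log u)}\det(I+uM). \]
Let $\alpha_g$ and $w_g$ be the eigenvalues of $\ts^{-1/2}A\ts^{-1/2}$ and of
$\ts^{1/2}w\ts^{1/2}$, arranged in opposite orders. Then
$\sum_g\alpha_gw_g\le\tr wA$. Diagonalize $\ts^{-1/2}A\ts^{-1/2}$, and use Jensen's
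inequality and the last display with $(\alpha,u)=(\alpha_g,w_g)$. We get
\begin{multline*}
\E\log\det\Big(I_n\otimes A+\frac{\bar B\bar B'}n\otimes\ts\Big)\\
\le n[\tr wA-m-\log\det w]+\log\det(I+M\otimes\ts w)+m\log(e\sqrt n).
\end{multline*}
Let $\bar P$ be the law of a row of $\bar B$ in the hybrid. Optimizing over
$(\sigma,a,w)$, we have proved that for all $\bar X$ and $\nu$
\[ \log\bar z(\bar X)\ge-nH(\nu|\bar P)-\frac n2\int|\bar X'b|^2d\nu
+nk\big(\cH(M)-C\sqrt\delta\big). \]

Now take $\bar X=X_k$, and let $\nu$ be the law of $b^{(k)}$ given $(X_k,U)$, for an
arbitrary $U$. Take expectations and apply \eqref{Gibbs} to $X_k$. The left side
of \eqref{down} is at least
\[ \cF_k-nI(b^{(k)};U|X_k)
+nk\,\E\cH\big(\E[b^{(k)}(b^{(k)})'|X_k,U]\big)-Cnk\sqrt\delta . \]
Since $k\ge\eps n$, the supremum over $U$ gives \eqref{down}.
\end{proof}

\subsection{End of the proof}
Start from the matrix with law $p$ and apply Proposition \ref{block} until fewer
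than $\delta n$ columns of law $p$ remain. Set these columns to zero, which
increases $\K$. Column $j$ is now Gaussian with some parameter $\sigma_j\in\cG$. By
Lemma \ref{holder} and \eqref{gaussup}, the logarithm of the final partition
function is at most $n\sum_j\ell(\sigma_j)+o(n^2)$. The terms $\ell(\sigma_j)$
cancel those accumulated in the replacements, and
\[ \limsup_n\log\|p\|_n\le\Lambda+\zeta_0+C\sqrt\delta . \]
Letting $\delta\to0$ and then $\zeta_0\to0$ gives \eqref{goal}. \qed

\section{Proof of Theorem \ref{tail}}

\subsection{Negative moments}
We prove a slightly more general statement, which is needed below. Let
$p_1,p_2$ have bounded densities. Suppose that $r_i$ columns have entries of law
$p_i$, with $r_i/n\to T_i\ge0$ and $T_1+T_2=T$. Then for $0<\theta<1-T$
\begin{equation}\label{two}
\lim_nn^{-2}\log\E(\det W)^{-\theta n/2}
=G_T(\theta)+T_1S_{p_1}(\theta)+T_2S_{p_2}(\theta).
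\end{equation}

Let $n\rho$ be the squared distance from one column to a fixed subspace of
dimension less than $r$. Take $\theta<\theta_1<1-T$. By Section \ref{geom},
$\PP(\rho\le u)\le(Cu)^{(n-r+1)/2}$ for all $u>0$, so
$\E\rho^{-\theta_1n/2}\le C^n$. By Gram--Schmidt orthogonalization, the moment in
\eqref{two} is finite. Also $\E\rho^{-\theta n/2}\ge C^{-n}$, because all entries of
the column are bounded by $C$ with probability at least $2^{-n}$.

Let $\mathbb Q$ be the law of $B$ tilted by $(\det W)^{-\theta n/2}$. We have
$(W^{-1})_{jj}=1/\rho$, where $n\rho$ is the squared distance from column $j$ to
the span of the others. Given the others, column $j$ is tilted by
$\rho^{-\theta n/2}$. Hence $\E_{\mathbb Q}\rho^{-(\theta_1-\theta)n/2}\le C^n$,
and so $\E_{\mathbb Q}\tr W^{-1}\le Cn$. By Jensen's inequality, for $\eta>0$,
\[ 1\ge\frac{\E\det(\eta I+W)^{-\theta n/2}}{\E(\det W)^{-\theta n/2}}
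=\E_{\mathbb Q}\det(I+\eta W^{-1})^{-\theta n/2}\ge e^{-C\eta n^2}. \]

Take $f_\eta(x)=\theta\log(1+x/\eta)$. By monotone convergence, as $\eta\downarrow0$,
\[ \Phi_{f_\eta}(v)+\frac\theta2\log\eta\ \downarrow\ \frac\theta2\log v+\Phi_0,\qquad
\Phi_0=\inf_{\int x\,d\mu=1}\Big\{I^{sp}(\mu)+\frac\theta2\int\log x\,d\mu\Big\}. \]
Lemma \ref{holder} and \eqref{formula}, which also holds with $\K$ in place of
$e^{-\frac n2\tr f(W)}$, show that the upper limit in \eqref{two} is at most
$-T\Phi_0+\sum_iT_iS_{p_i}(\theta)$.

For the converse, choose $\nu_i$ with $H(\nu_i|p_i)<\infty$ and variance
$v_i\in(0,\infty)$. Divide the columns of type $i$ by $\sqrt{v_i}$, and call
$\widetilde W$ the resulting matrix. Then
$\det W\le v_1^{r_1}v_2^{r_2}\det(\eta I+\widetilde W)$. Let $c$ be the vector of
rescaled means of the $\nu_i$. For $v>1$, a rescaled row satisfies
$|b-c|^2\le vr$ with probability at least $\exp(-\sum_ir_iH(\nu_i|p_i)-o(n))$.
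Apply Proposition \ref{lower} to $f_\eta$, let $v\downarrow1$ and
$\eta\downarrow0$, and optimize over the $\nu_i$. This gives the matching lower
bound.

Finally, the case $p_1=p_2=\gamma_1$ and \eqref{Bart} show that
$-T\Phi_0=G_T(\theta)$. This proves \eqref{two}, and with it part (1).

\subsection{Selecting an optimizer}
The function $S_p$ need not be differentiable. At a corner we shall use two types
of columns, given by the next lemma.

\begin{lem}\label{select}
Let $0<\theta<1$ and $\eps>0$, and let $\beta$ be the left or the right derivative
of $S_p$ at $\theta$. There is a probability measure $\tilde p$ with
$|\log d\tilde p/dp|\le\eps$ such that both one-sided derivatives of
$S_{\tilde p}$ at $\theta$ are within $\eps$ of $\beta$.
\end{lem}

\begin{proof}
Let $\mathcal M$ be the compact set of maximizers $(\lambda,c)$ in \eqref{Sp}. The
one-sided derivatives of $S_p$ are the extreme values of
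$\frac12\log(\lambda/\theta)$ on $\mathcal M$. Let $(\lambda_0,c_0)\in\mathcal M$
give the value $\beta$. Let $\mathcal M_1$ be the part of $\mathcal M$ where
$|\log(\lambda/\lambda_0)|\ge\eps$. All its values of $\lambda$ lie on the same
side of $\lambda_0$.

Let $\nu_{\lambda,c}$ be the probability measure proportional to
$e^{-\lambda(x-c)^2/2}p(dx)$. A mixture of these over $\mathcal M_1$ has an entire
function as its density with respect to $p$. On the real line this function decays
strictly faster, or strictly slower, than $e^{-\lambda_0(x-c_0)^2/2}$. Since $p$
is absolutely continuous, the mixture cannot equal $\nu_{\lambda_0,c_0}$. The
mixtures form a compact convex subset of $L^1(p)$. By the Hahn--Banach theorem,
there is a bounded $\varphi$ whose integral against $\nu_{\lambda_0,c_0}$ exceeds
its integral against every $\nu_{\lambda,c}$ with $(\lambda,c)\in\mathcal M_1$.

Take $\tilde p$ proportional to $e^{u\varphi}p$. Up to a constant, this adds
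$u\int\varphi\,d\nu_{\lambda,c}+O(u^2)$ to the function maximized in \eqref{Sp}.
As $u\downarrow0$, the new maximizers can therefore accumulate only in
$\mathcal M\setminus\mathcal M_1$. Any small $u>0$ will do.
\end{proof}

\subsection{End of the proof}
The upper bound in part (2) follows from part (1) and Markov's inequality. For the
lower bound, let $\bar\cR(\xi)$ be the supremum, over all sequences with
$r/n\to T$, of
\[ \limsup_n\,-n^{-2}\log\PP(n^{-1}\log\det W\le\xi). \]
We must show that $\bar\cR\le\cR$. The function $\bar\cR$ is nonincreasing, and
\begin{equation}\label{lip}
\bar\cR(\xi-y)\le\bar\cR(\xi)+\tfrac12(1-T)\,y\qquad(y>0).
\end{equation}
To prove \eqref{lip}, condition on the first $r-2$ columns and project the last two
on the orthogonal complement of their span. The projections are i.i.d., and each
lies in a ball of radius $C\sqrt n$ with probability at least $2^{-n}$. Cut this
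ball into $(C_2e^{yn/2})^{n-r+2}$ cells of diameter at most
$\sqrt n\,e^{-yn/2}/C$. By the Cauchy--Schwarz inequality, both projections fall in
the same cell with probability at least $\exp(-\frac12(1-T)yn^2-o(n^2))$. In that
case the last two columns multiply $\det W$ by at most $e^{-yn}$.

Suppose first that $-\xi/2$ is a subgradient of $L_T$ at some
$\theta\in(0,1-T)$. Then
\[ -\frac\xi2=\frac{dG_T}{d\theta}(\theta)+T_1\beta_1+T_2\beta_2, \]
where $T_1+T_2=T$ and $\beta_1,\beta_2$ are the one-sided derivatives of $S_p$ at
$\theta$. Take $p_1,p_2$ from Lemma \ref{select}, and consider the model with two
types of columns. The limit \eqref{two} is within $\eps$ of $L_T(\theta)$, and its
one-sided derivatives at $\theta$ are within $\eps$ of $-\xi/2$. Tilt this model by
$(\det W)^{-\theta n/2}$. By Markov's inequality,
$|n^{-1}\log\det W-\xi|\le3\eps$ with tilted probability tending to one. Undoing
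the tilt and the change from $p$ to $p_1,p_2$, we get
\[ \bar\cR(\xi+3\eps)\le-\frac{\theta\xi}2-L_T(\theta)+4\eps=\cR(\xi)+4\eps . \]
By \eqref{lip}, $\bar\cR(\xi)\le\cR(\xi)$.

The levels $\xi$ just treated form an interval. For each $\theta$, choose such a
level $\xi_\theta$. If $\xi$ lies to the right of the interval, then
\[ \bar\cR(\xi)\le\cR(\xi_\theta)\le L_T(2\theta)-2L_T(\theta)\longrightarrow0\le\cR(\xi)
\qquad(\theta\downarrow0). \]
If $\xi$ lies to the left, \eqref{lip} gives
\[ \bar\cR(\xi)\le-\frac{\theta\xi}2-L_T(\theta)+\frac{1-T-\theta}2(\xi_\theta-\xi). \]
Let $\theta\uparrow1-T$. Since $\xi_\theta$ decreases and stays above $\xi$, the last
term vanishes, and again $\bar\cR(\xi)\le\cR(\xi)$. \qed

\end{document}
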